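\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}
\newcommand{\vpi}{\varpi}
\newcommand{\vep}{\varepsilon}
\newcommand{\fro}{{\mathfrak o}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frX}{{\mathfrak X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Iw}{{\rm Iw}}
\newcommand{\res}{{\rm res}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\ini}{{\rm in}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

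\begin{document}

\title[Holonomic representations of $\GL(2,L)$]{Holonomic locally analytic representations of $\GL(2,L)$ and their decomposition by depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a finite extension of $\Q_p$. We consider admissible locally $L$-analytic representations of $\GL_2(L)$ with central and infinitesimal character and of canonical dimension at most one. We prove that each of them is a direct sum of representations of finite length. There is no restriction on $L$ or $p$, and no Banach completion is assumed. The main step is an inequality for characteristic cycles along an edge of the Bruhat--Tits tree. As an application we obtain an exact functor from representations of finite length to generalized $(\varphi,\Gamma)$-modules over the Robba ring. It kills only the finite-dimensional representations, and it is fully faithful away from the locally algebraic ones.
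\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G=\GL_2(L)$, where $L$ is a $p$-adic field. In \cite{PSS}, Patel, Schmidt and Strauch describe the admissible locally $L$-analytic representations of $G$ with trivial infinitesimal character as equivariant arithmetic $\cD$-modules on the formal models of ${\mathbb P}^1$. Over the real numbers, localization comes with a finiteness theorem, because the relevant $\cD$-modules are holonomic and so have finite length. Here one has a tower of modules, one for each radius of analyticity. If the representation has canonical dimension at most one, then each module in the tower has finite length. But nothing bounds these lengths along the tower, and it is not clear that an irreducible subrepresentation exists at all. This paper shows that the action of the whole group $G$ forces the tower to split.

Call an admissible locally $L$-analytic representation of $G$ {\it holonomic} if it has a central character, an infinitesimal character, and canonical dimension at most one. Our main result is Theorem \ref{main}:

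\medskip
{\it Every holonomic representation of $\GL_2(L)$ is a countable direct sum of representations of finite length.}
\medskip

In particular, indecomposable holonomic representations have finite length, and non-zero ones have irreducible subrepresentations and quotients. Finite length itself cannot be expected: a sum of supercuspidal smooth representations with fixed central character and depth tending to infinity is holonomic.

Section \ref{algebras} sets up a microlocalization of distribution algebras. Deep congruence subgroups are almost commutative, so their convolution product extends to polyannuli in the cube of the character variety $\frX$ of $\fro$. Section \ref{cycles} contains the key point. We follow the characteristic cycle of a holonomic module along an edge of the tree. A certain slope can only increase on the way, and it changes sign when the edge is flipped. At a vertex it is non-negative, because $\GL_2({\mathbb F}_q)$ permutes $q+1$ rational lines. So the slope is zero throughout. It follows that, at suitable radii, the characteristic cycle is a multiple of the sum of the rational nilpotent lines.

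In section \ref{sheaves} we turn the part of the module along these lines into a coherent sheaf on $\frX$. Section \ref{decomposition} proves the main result by gluing. Section \ref{functor} gives an application in the spirit of Colmez's functor (Theorems \ref{exact} and \ref{ff}):

\medskip
{\it There is an exact contravariant functor $\Delta$ from holonomic representations of finite length, with given central and infinitesimal character, to generalized $L$-analytic $(\varphi,\Gamma)$-modules over the Robba ring of $\frX$. It kills exactly the finite-dimensional representations. The map
$$\Hom_G(\Pi_2,\Pi_1)\lra\Hom_{\varphi,\Gamma}(\Delta(\Pi_1),\Delta(\Pi_2))$$
is bijective if $\Pi_1$ has no non-zero finite-dimensional subrepresentation and $\Pi_2$ has no non-zero $\mathfrak{sl}_2$-finite quotient.}
\medskip

We do not determine the essential image of $\Delta$, and we say nothing about representations of larger dimension.

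We comment on related work. For smooth representations, the decomposition by depth goes back to Bernstein and Moy--Prasad \cite{MP}. The finite length theorems for locally analytic representations that we know of concern either specific representations, such as those of the first Drinfeld covering \cite{AW23}, or the analytic vectors of a Banach representation \cite{CD,DPS}. The most recent is Ding's theorem \cite{Ding} on the $\Q_p$-analytic vectors of admissible Banach representations with infinitesimal character, for $p>2$ or $L=\Q_p$. There the integral structure bounds the multiplicities at all radii, and we have no such structure. Microlocal methods for distribution algebras are due to Ardakov and Wadsley \cite{AW13}, and the proof of \ref{flat} adapts an argument from \cite{AW19}.

The passage from representations to $(\varphi,\Gamma)$-modules, and the space $\Delta\boxtimes{\mathbb P}^1$, are Colmez's \cite{Col10}. In \cite{Col16} he attaches representations of $\GL_2(L)$ to trianguline modules. Recovering the opposite nilpotent from the Casimir operator is Dospinescu's idea \cite{Dos}. Localizing a dual representation along the unipotent radical is modelled on a construction made modulo $p$ in \cite{BHHMS}. For locally analytic representations over $\Q_p$, Breuil and Ding \cite{BD} define functors on $(\varphi,\Gamma)$-modules and represent them in special cases. The theory of $(\varphi,\Gamma)$-modules on $\frX$ is due to Berger, Schneider and Xie \cite{BSX}.

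\medskip
{\it Notation.} $L$ has ring of integers $\fro$, uniformizer $\vpi$ and residue field ${\mathbb F}_q$. Coefficients lie in a finite extension $K$ of $L$, and $D(H)$ is the algebra of locally $L$-analytic distributions on $H$. We put
$$n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad \bar n(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\quad \tau=\begin{pmatrix}\vpi&0\\0&1\end{pmatrix},\quad \omega=\begin{pmatrix}0&1\\ \vpi&0\end{pmatrix},$$
and $\Gamma={\rm diag}(\fro^\times,1)$. The Iwahori subgroup $\Iw$ consists of the elements of $\GL_2(\fro)$ that are upper triangular modulo $\vpi$. In $\frg=\mathfrak{sl}_2$, let $e,f$ be the derivatives of $n,\bar n$, and let $h={\rm diag}(\frac12,-\frac12)$.

We work with the coadmissible module $M=\Pi'$. The centre of $G$ acts by a character, and $\Omega=h^2+h+fe-\theta$ kills $M$ for some $\theta\in K$. The condition on the dimension means that $\Ext^i_{D(H)}(M,D(H))=0$ for $i=0,1$ and $H\subset\SL_2(L)$ compact open. Submodules of $M$ are closed and $G$-stable unless stated otherwise. Let $J\subset U(\frg)$ be the annihilator of the simple finite-dimensional module killed by $\Omega$, or the unit ideal if there is none. We call $\Pi$ {\it $\frg$-finite} if $JM=0$.

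\section{The algebras $A(U)$ and their modules}\label{algebras}

\subsection{Levels on the character variety}

Let $\frX$ be the variety of locally $L$-analytic characters $\eta$ of $\fro$. By \cite{ST01}, $D(\fro)=\cO(\frX)$, and over ${\mathbb C}_p$ the variety $\frX$ is the Lubin--Tate disc. Under this isomorphism the function $t(\eta)=\eta'(0)$ is a constant multiple of the Lubin--Tate logarithm. Put $[u]\eta=\eta(u\,\cdot)$.

For rational $l<0$, let $\frX_{\le l}$ be the disc of characters $\exp(t\,\cdot)$ with $|t|\le|p|^{1/(p-1)}|\vpi|^{-l}$. For $l\ge0$, put $\frX_{\le l}=[\vpi]^{-1}\frX_{\le l-1}$. These concentric discs are $\fro$-submodules, and they define the {\it level} of a point. We write $\frX_I$ for the locus of levels in an interval $I$. The following facts are read off from the Lubin--Tate logarithm.

\begin{itemize}
\item The supremum of $|t|$ on $\frX_{\le l}$ is $|p|^{1/(p-1)}|\vpi|^{-l}$. The zeros of $t$ other than the origin have integral levels $\ge0$.
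\item If the finite endpoints of $I$ are $>-1$, then $[\vpi]^{-1}\frX_I=\frX_{I+1}$.
\item Up to an additive constant, the logarithm to base $|\vpi|^{-1}$ of the radius of $\frX_{\le l}$ is $\rho(l)$. Here $\rho(l)=l$ for $l\le0$ and $\rho(l)=l/q$ for $0\le l\le1$. In a coordinate $z$, the dominant monomial of $t$ is $z$ for $l<0$ and $z^q$ for $0<l<1$.
\end{itemize}

Each closed disc has a coordinate over a finite extension of $K$, obtained by approximating the Lubin--Tate coordinate. We enlarge $K$ without comment so that this coordinate exists and the radii under discussion lie in $|K^\times|$. All our objects are defined over the original field, and all our assertions descend to it.

\subsection{Frames and cells}

Put $C=30$. A {\it frame} is a triple $\bN=(N_+,N_0,N_-)\in\Z^3$ with $|N_++N_--2N_0|\le C$ and $N_0\ge N^*$, where $N^*$ is a large constant. The chart
$$\fro^3\ni a\longmapsto n(\vpi^{N_+}a_+)\exp(\vpi^{N_0}a_0h)\,\bar n(\vpi^{N_-}a_-)$$
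parametrizes a subgroup $G_\bN\subset\SL_2(L)$. It identifies $D(G_\bN)$ with $\cO(\frX^3)$ as a vector space. We denote the three coordinates on $\frX^3$ by $x,z,y$, in this order.

A {\it cell} is a triple $U=(I_+,I_0,I_-)$ of closed intervals with rational or infinite lower endpoint and rational upper endpoint. An entry $l$ stands for $(-\infty,l]$, and $\{l\}$ for a single level. The cell {\it lies in} $\bN$ if the finite endpoints of each $I_i-N_i$ belong to $(-1,C]$. We then put
$$A_\bN(U)=\cO\big(\frX_{I_+-N_+}\times\frX_{I_0-N_0}\times\frX_{I_--N_-}\big),$$
with the supremum norm.

\begin{prop}\label{star}
Let $0<\hbar<1$. If $N^*$ is large enough, the following holds for every cell $U$ lying in a frame $\bN$.

(i) Convolution on $D(G_\bN)$ extends to an associative product $\star$ on $A_\bN(U)$ with $\|F\star F'-FF'\|\le\hbar\|F\|\|F'\|$. It agrees with the usual product if $F$ is a function of $x$, or if $F$ and $F'$ are functions of the same coordinate. The element $\Omega$ is central.

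(ii) If $U$ also lies in a frame $\bN'\ge\bN$, then $A_\bN(U)=A_{\bN'}(U)\otimes_{D(G_{\bN'})}D(G_\bN)$.

(iii) Let $g\in\GL_2(\fro)\cup\{\omega,\tau^{\pm1}\}$ carry the Lie lattice of $\bN$ to that of a frame $\bN'$. Suppose that the induced automorphism of $\frX^3$ identifies $U$ with a cell $U'$. Then conjugation by $g$ extends to an isomorphism $A_\bN(U)\simeq A_{\bN'}(U')$. It differs from the isomorphism of function spaces by an operator of norm at most $\hbar$.
\end{prop}

\begin{proof}
In the chart the group law is $a+b+\epsilon(a,b)$. As $N^*\ra\infty$, the series $\epsilon$ tends to zero uniformly on every fixed polydisc. Expand
$$\exp\langle t,\epsilon(a,b)\rangle=1+\sum_{\alpha,\beta}c_{\alpha\beta}(t)\,a^\alpha b^\beta .$$
Multiplying a distribution by $a_i$ corresponds to an invariant derivation $\partial_i$ on $\frX^3$. Convolution is therefore given by
$$F\star F'=FF'+\sum_{\alpha,\beta}c_{\alpha\beta}(t)\,\partial^\alpha F\,\partial^\beta F' .$$
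On all cells in question, the functions $t_i$ and the operators $\partial_i$ are bounded by a constant. For any fixed $R$ and large $N^*$ we have $\|c_{\alpha\beta}\|\le\hbar R^{-|\alpha|-|\beta|}$. This gives convergence and the estimate. The other assertions of (i) are identities between convergent multidifferential operators. Such identities can be checked on Dirac distributions.

The proof of (iii) is the same, since conjugation is ${\rm Ad}(g)$ plus a small series. For (ii), note that the polyannulus for $\bN$ is the full preimage of the polyannulus for $\bN'$. So the Dirac distributions at coset representatives form a basis for the commutative product, with constants that depend only on $C$. By (i) they also form a basis for $\star$.
\end{proof}

We fix $\hbar$ so small that its product with the ratio of any two radii of levels in $(-1,C]$ is less than $1$. We also take $N^*$ so large that the terms $h$ and $\theta$ of $\Omega$ are negligible. We drop $\star$ from the notation, and we drop $\bN$ when it is clear. The unit ball of $A(U)$ reduces to a commutative algebra of finite type over the residue field $k$ of $K$. So $A(U)$ is noetherian, and submodules of finitely generated modules are closed.

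\begin{lemma}\label{flat}
If $U'\subset U$ lie in the same frame, then $A(U')$ is flat over $A(U)$.
\end{lemma}

\begin{proof}
We may change one endpoint at a time. Write $A=A(U)$. Suppose that $U'$ is given by $|v|\le1$, where $v$ is a multiple of a coordinate. Consider the complex of right $A$-modules
$$0\lra A\langle X\rangle\xrightarrow{\ X-v\ }A\langle X\rangle\xrightarrow{\ X\mapsto v\ }A(U')\lra0 .$$
Its commutative analogue has a contracting homotopy of norm $1$, and the differentials differ by operators of norm less than $1$. So the complex is exact. It remains to show that $X-v$ is injective on $\cN\langle X\rangle$ for every finitely generated $A$-module $\cN$.

The derivation ${\rm ad}(v)$ has norm less than $1$. By the binomial formula, $\cN_0=\{m: v^jm\ra0\}$ is a submodule, and hence closed. By the Banach--Steinhaus theorem the powers of $v$ are uniformly bounded on $\cN_0$. If $\sum m_iX^i$ is in the kernel, then $v^{i+1}m_i=0$, so $m_i\in\cN_0$. Moreover $m_i=v^jm_{i+j}\ra0$ as $j\ra\infty$. Thus $m_i=0$.

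If $U'$ is given by $|v|\ge1$, use $1-Xv$, which is always injective. Flatness on the other side is proved in the same way.
\end{proof}

We write $\cN(U')=A(U')\otimes_{A(U)}\cN$. The proof shows that $\cN(U')=\cN$ if $U'$ is given by $|v|\le1$ and $v$ is power-bounded on $\cN$.

\subsection{The modules $M(U)$}

We only use cells whose finite endpoints are within distance $8$ of some point $(r+j,r,r-j)$ with $r$ large. For such a cell put
$$M(U)=A_\bN(U)\otimes_{D(G_\bN)}M .$$
By \ref{star} (ii) this does not depend on $\bN$. We write $\res_U$ for the natural maps to $M(U)$. An element $g$ as in \ref{star} (iii) gives an isomorphism $M(U)\simeq M(gU)$. On levels,
$$\tau(l_+,l_0,l_-)=(l_++1,l_0,l_--1),\qquad \omega(l_+,l_0,l_-)=(l_--1,l_0,l_++1).$$

Let $P_r=(r,r,r)$ with $n-1<r<n$, and use the frame $(n,n,n)$. Then $A(P_r)$ is a completion of $U(\frg)$, and $\GL_2(\fro)$ acts on $M(P_r)$. The algebras $A(P_r)\otimes_{D(G_{(n,n,n)})}D(H)$ present $D(H)$ as a Fr\'echet--Stein algebra, cf.\ \cite[5.3]{Em}. So $M=\varprojlim_r M(P_r)$, the image of $M$ in $M(P_r)$ is dense, and $M\mapsto M(P_r)$ is an exact functor to finitely generated modules \cite[3.1, 3.2]{ST03}. It is compatible with the formation of $\Ext^i(M,D(H))$ \cite[8.4]{ST03}. By \ref{flat} and conjugation by powers of $\tau$, every $M(U)$ is finitely generated and exact in $M$.

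Let $\cN$ be a finitely generated $A(P_r)$-module killed by $\Omega$. The closure $\bar J$ of $J$ in $A(P_r)$ has finite codimension. So $\cN/\bar J\cN$ is the largest finite-dimensional quotient of $\cN$.

\begin{lemma}\label{sheaf}
(i) For a finite covering of $U$ by cells in one frame, the augmented alternating \v{C}ech complex of $M$ is exact.

(ii) Put $l^\natural=\frac12(\max I_++\max I_-)$. If $l_0>l^\natural$ is not an integer, then $M(I_+,\{l_0\},I_-)=0$. The module $M(I_+,l_0,I_-)$ does not change when $l_0\ge l^\natural$ varies between two consecutive integers.

(iii) Let $U'\subset U$ be obtained by lowering some upper endpoints. Suppose that $M$ vanishes on each face of $U'$ on which such an endpoint is attained. Then $M(U)\ra M(U')$ has an $A(U)$-linear section, called extension by zero.

(iv) For $U'\subset U$ obtained by lowering upper endpoints, an $A(U)$-module quotient $\cN$ of $M(U')$ by a closed submodule is an $A(U')$-module. If $\cN$ is finitely generated over $A(U)$ and $\cN(U')=0$, then $\cN=0$.
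\end{lemma}

\begin{proof}
For $A(-)$, the complex in (i) is exact by Tate's theorem. It is bounded and consists of flat modules, so it stays exact after tensoring. In (ii), the term $h^2$ dominates $\Omega$ on $(I_+,\{l_0\},I_-)$, so $\Omega$ is invertible there. The relation $\Omega=0$ also shows that $h$, normalized to have norm $1$ at level $l^\natural$, is power-bounded on the module. For (iii), apply (i) to the product subdivision of $U$ that contains $U'$. Part (iv) holds because $A(U)$ is dense in $A(U')$.
\end{proof}

From now on, $(I_+,I_-)$ denotes the cell $(I_+,l_0,I_-)$ with $l_0$ slightly larger than $l^\natural$.

\section{Characteristic cycles along an edge of the tree}\label{cycles}

In this section $M$ is holonomic and $n$ is a large integer. We use the frame $(n-1,n,n)$, in which $\omega$ interchanges $x$ and $y$. We encode a pair of levels by
$$\xi=(\xi_+,\xi_-)=\big(\rho(l_+-n+1),\ \rho(l_--n)\big).$$
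The point $\xi$ ranges over the region $\cS$ given by $-1<\xi_\pm<\frac1{3q}$ and $-1<\xi_++\xi_-<0$. Let $U_\xi=(l_+,l^\natural,l_-)$, and let $\|\cdot\|_\xi$ be the corresponding Gauss norm, which is also defined for irrational $\xi$. All the $U_\xi$ are contained in $W=(n-\frac23,n-\frac18,n+\frac13)$. On $W$ we may use $h$ as the middle coordinate.

\subsection{The polynomials $F_\xi$}

\begin{para}\label{defF}
Let $\xi$ be rational. After rescaling the coordinates, $A(U_\xi)$ reduces to $k[x,h,y]$ and $\Omega$ reduces to $h^2+\bar e(x)\bar f(y)$. At least one of $\xi_\pm$ is negative, so $\bar e$ or $\bar f$ is linear. Hence the quotient by the reduction of $\Omega$ is a domain, finite over $k[x,y]$.

On $W$ the term $h^2$ dominates $\Omega$. By Weierstrass division, every element of $A(W)/\Omega$ is uniquely of the form $Q_0(x,y)+Q_1(x,y)h$. So $A(W)/\Omega$ embeds in $A(U_\xi)/\Omega$ and is a noetherian domain. Holonomicity gives
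$$\Hom(M(W),A(W)/\Omega)=\Ext^1_{A(W)}(M(W),A(W))=0 .$$
Thus $M(W)$ is a torsion module over $A(W)/\Omega$. Fix generators $m_1,\dots,m_g$ of $M(W)$, and non-zero elements $Q^{(i)}$ of the above form with $Q^{(i)}m_i=0$.

Let $\overline M_\xi$ be the reduction of the lattice in $M(U_\xi)$ spanned by the $m_i$. It is a finitely generated torsion $k[x,y]$-module. Let $F_\xi\in k[x,y]$ be an equation for its divisor. Up to a scalar, $F_\xi$ does not depend on the lattice. For $d\in\Q^2$, let $\ini_dF$ be the sum of those terms $x^ay^b$ of $F$ for which $d_+a+d_-b$ is maximal.
\end{para}

\begin{lemma}\label{initial}
For rational $\xi$ and $d$, and small rational $\vep>0$, one has $F_{\xi+\vep d}=\ini_dF_\xi$ up to scalars and rescaling of the variables.
\end{lemma}

\begin{proof}
Extend $d$ to a weight on $k[x,h,y]$ by giving $h$ the one-sided derivative of its logarithmic radius in the direction $d$. Then $h^2$ has maximal weight in the reduction of $\Omega$. Homogenize all relations of $\overline M_\xi$ with a new variable $X$. This gives a graded module $R$ without $X$-torsion, finite over $k[x,y,X]$, with $R/(X-1)=\overline M_\xi$. The divisor of $R$ is the homogenization of $F_\xi$. Hence the divisor of $R/XR$ is $\ini_dF_\xi$.

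Choose the first two maps of a graded free resolution of $R$. By \ref{flat}, the relations among the $m_i$ over $A(W)$ are dense in the relations over $A(U_\xi)$. The same is true for relations among relations. So the resolution at $X=1$ lifts to a complex
$$A(W)^{g_2}\lra A(W)^{g_1}\lra A(W)^g$$
of matrices of norm at most $1$ at $\xi$. By including redundant relations we may assume that its cokernel is $M(W)$.

For an element of $A(W)$ and small $\vep$, the leading part at $\xi+\vep d$ is $\ini_d$ of the leading part at $\xi$. Norm the basis vectors according to their degrees. Then the complex reduces at $\xi+\vep d$ to the resolution at $X=0$, which is exact in the middle. So the cokernel on unit balls is torsion-free. It is therefore a lattice in $M(U_{\xi+\vep d})$, with reduction $R/XR$.
\end{proof}

Call a point $\xi\in\cS$ {\it regular} if there are $j\ge 0$ and a matrix $E$ over $A(W)$ with
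$$\big((xy)^j-E\big)(m_i)_i=0,\qquad \|E\|_\xi<\|(xy)^j\|_\xi .$$
This is an open condition on $\xi$.

\begin{lemma}\label{regular}
(i) The non-regular points lie in a finite union $\cT$ of rational line segments.

(ii) A rational point $\xi$ is regular if and only if $F_\xi$ is a monomial.

(iii) Let $I_+\times I_-$ be a small rational rectangle of levels around a regular point. Then $M(I_+,I_-)=0$. For $l_-\in I_-$, the module $M(I_+,l_-)$ is independent of $l_-$ and finite over $\cO(\frX_{I_+-n+1})$.

(iv) At the rational points of such a rectangle, $F_\xi=x^ay^b$ with constant $a$ and $b$. The exponent $b$ is the rank of the module in (iii).
\end{lemma}

\begin{proof}
(i) On each quadrant, the logarithmic size of a term $x^ay^bh^\epsilon$ with $\epsilon\in\{0,1\}$ is an affine function of $\xi$. Different terms give different linear parts, because $h$ contributes the slope $\frac12$ in a direction in which $\xi_\pm<0$. Only finitely many terms of $Q^{(i)}$ can be maximal on $\cS$. So outside finitely many segments, among which we include the axes, each $Q^{(i)}$ has a single dominant term. If this term contains $h$, multiply by $h$ and use $\Omega$. Then multiply by a suitable monomial.

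(ii) Regularity means that a power of $xy$ kills $\overline M_\xi$. Here we use again that relations over $A(W)$ are dense. So regularity implies that $F_\xi$ is a monomial. Conversely, if $F_\xi$ is a monomial, then $\overline M_\xi[1/xy]$ is finite-dimensional. It is the reduction of $M(\{l_+\},\{l_-\})$, which is thus a finite-dimensional $\frg$-module. On it, $e$ or $f$ is both nilpotent and invertible. So it vanishes, and $\overline M_\xi[1/xy]=0$.

(iii) The strict inequality holds at the corners of the rectangle. So $(xy)^j-E$ is invertible over $A(I_+,I_-)$, and $M(I_+,I_-)=0$. Independence of $l_-$ follows from \ref{sheaf} (i). On the cell $(I_+,l_-)$ the function $x$ is invertible. The relation then shows that $y$ is nilpotent on the reduction, and so is $h$. This gives finiteness.

(iv) The rank of $M(\{l_+\},l_-)$ over the functions on the circle is the dimension of $\overline M_\xi\otimes_{k[x]} k(x)$, which is $b$. The rank is constant on an annulus. The argument for $a$ is symmetric.
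\end{proof}

\subsection{Good radii}

For a rational number $r\in(n-1,n-\frac34)$, let $\xi_r=(\frac{r-n+1}q,\,r-n)$. This is the point with levels $(r,r)$. Let $S_r\subset\cS$ be the segment from $\xi_r$ to its mirror image, which has levels $(r-1,r+1)$. It has direction $d=(-1,1)$, and $\omega$ reverses it.

The reduction of $M(P_r)$ in the frame $(n,n,n)$ lives on the nilpotent cone $h^2+ef=0$. Its one-dimensional part is the {\it characteristic cycle} of $M$ at radius $r$. The lines on the cone are indexed by ${\mathbb P}^1$. We call a line rational if it corresponds to a point of ${\mathbb P}^1({\mathbb F}_q)$.

\begin{thm}\label{good}
For all but finitely many $r\in(n-1,n-\frac34)\cap\Q$ the following holds.

(i) Every interior point of $S_r$ is regular, and so is every point near $\xi_r$ with $l_+\ne l_-$.

(ii) The characteristic cycle at radius $r$ is a multiple of the sum of the $q+1$ rational lines.
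\end{thm}

\begin{proof}
Excluding finitely many $r$, we may assume that $S_r\cap\cT$ is finite, and that near $\xi_r$ the set $\cT$ is contained in the line $l_+=l_-$.

{\it The edge.} On $S_r\setminus\cT$ the exponents $(a,b)$ are locally constant. At an interior point $\xi\in S_r\cap\cT$ they change from those of $\ini_{-d}F_\xi$ to those of $\ini_dF_\xi$, by \ref{initial}. So $b-a$ jumps by the difference between the largest and the smallest weight in $F_\xi$. The jump is non-negative. If it is zero, then $F_\xi=\ini_dF_\xi$ is a monomial. Since $\omega$ interchanges $a$ and $b$, the final value of $b-a$ is minus its initial value. Hence the initial value is $\le0$. If it is $0$, then there are no jumps and all interior points are regular.

{\it The vertex.} At $\xi_r$ we have $\bar e=x^q$ and $\bar f=y$. The unit ball of $A(P_r)$ in the frame $(n-1,n,n)$ is finite over the unit ball in the frame $(n,n,n)$. So the projection of the characteristic cycle to the $(e,f)$-plane has an equation $F^\natural$ with $F^\natural(x^q,y)=F_{\xi_r}^q$.

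By \ref{initial}, the initial form of $F_{\xi_r}$ is a monomial in every direction that is not parallel to the line $l_+=l_-$. So $F^\natural$ is homogeneous, and the characteristic cycle is a sum of lines through the origin. Let $\mu$ be their total multiplicity. The cycle is invariant under $\GL_2(\fro)$. So all rational lines occur with the same multiplicity $m$, and $\mu\ge(q+1)m$.

Each line maps isomorphically onto its image in the $(e,f)$-plane. The only line over $e=0$ is rational. So the term of $F^\natural$ of lowest degree in $e$ is $e^mf^{\mu-m}$. The initial exponents on $S_r$ are therefore $a=m$ and $b=(\mu-m)/q$, and
$$b-a=\frac{\mu-(q+1)m}q\ \ge\ 0 .$$

Both inequalities must be equalities. This proves (i) and (ii).
\end{proof}

We call such an $r$ {\it good} for $M$. The proof shows that $a=b=m$ on the whole interior of $S_r$.

\section{The sheaves $\Delta_r$ on $\frX$}\label{sheaves}

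\subsection{Tubes}

\begin{para}
Let $r$ be good. In terms of levels, $S_r$ is the graph of a decreasing function from $[r-1,r]$ to $[r,r+1]$. Truncate its values to $[r+\vep,r+1-\vep]$, with $\vep$ small, and call the result $\gamma$. By \ref{good} (i) and its mirror image, every point of the graph of $\gamma$ is regular.

An {\it $r$-tube} over a short interval $I\subset[r-1,r]$ is a cell $T=(I,l_-)$ as in \ref{regular} (iii), with $l_-$ close to $\gamma(I)$. On the graph we have $l_+<l_-<l_++2$. So $\Iw$ preserves $T$ and acts on $M(T)$. In particular $n(\fro)$ acts, and this makes $M(T)$ a finite module over $\cO(\frX_I)$. By \ref{sheaf} (i), these modules glue to a coherent sheaf $\cD$ on $\frX_{[r-1,r]}$, of rank $m/q^{n-1}$.

The torsion of $\cD(I)$ is finite-dimensional and stable under $h$ and $e$. So $e$ is nilpotent on it. It is therefore supported at integral levels, and it is the largest finite-dimensional $\frg$-submodule of $\cD(I)$.

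Write $\varphi$ for $[\vpi]$. For $I\subset[r-1+j,r+j]$ put
$$\Delta_r(I)=(\varphi^{j})^*\cD\,(I)=\bigoplus_{u\in\fro/\vpi^j}n(u)\tau^j\,\cD(I-j).$$
There is a map $\beta:M\ra\Delta_r(I)$, whose $u$-component is $\res_T(\tau^{-j}n(-u)m)$.
\end{para}

\begin{lemma}\label{section}
Let $j\in\{0,1\}$. Let $T$ be the translate by $\tau^j$ of an $r$-tube, lying over $I$. Let $Y=(I,l_0,l_-)$ be a cell containing $T$, with $\max I\le l_0\le l_-$. Then $\beta$ extends to an $A(Y)$-linear map $p:M(Y)\ra\Delta_r(I)$. This map is surjective and has a unique $A(Y)$-linear section $s$.
\end{lemma}

\begin{proof}
The inequalities show that $n(\fro)$ preserves $Y$. We write $n(u)T$ for the corresponding twist of $A(T)$ as an $A(Y)$-algebra. Then $p$ is the sum of the restriction maps to the $n(u)T$. By \ref{regular} (iii) and \ref{sheaf} (ii), (iii), we can extend by zero from $T$ to $Y$. We define $s$ on $n(u)M(T)$ by conjugating this extension.

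To see that $ps=1$, we must show for $j=1$ and $u\in\fro^\times$ that every $A(Y)$-linear map $n(u)M(T)\ra M(T)$ is zero. Work in a frame with $N_+=N_0=N_-$. The middle level of $T$ is less than $\min I$. By \ref{star} (iii), conjugation by $n(u)$ carries $z$ to a function that has the same absolute value as $x$ on $T$, up to a smaller error. So $z$ acts invertibly on $n(u)M(T)$, and its inverse has norm less than $\|z\|_T^{-1}$. On $M(T)$ it has norm at most $\|z\|_T$. So there is no non-zero map.

By flatness, $\ker p$ vanishes on every $n(u)T$. By \ref{sheaf} (iv) there is no non-zero map $\Delta_r(I)\ra\ker p$. Hence $s$ is unique.
\end{proof}

By uniqueness, $s$ commutes with $n(\fro)$, with restriction to subintervals, and with restriction to smaller cells $Y$ of the same kind.

\begin{prop}\label{junction}
The map $p:\cD(\{r\})\ra\varphi^*\cD\,(\{r\})$ is an isomorphism.
\end{prop}

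\begin{proof}
Apply \ref{section} with $j=1$ and with $Y$ the $r$-tube over $\{r\}$. The map is surjective. Both sides are torsion-free of the same rank.
\end{proof}

Gluing along the pull-backs of this isomorphism, we obtain a coherent sheaf $\Delta_r$ on $\frX_{[r-1,\infty)}$. It comes with an isomorphism $\varphi^*\Delta_r\simeq\Delta_r|_{[r,\infty)}$ and a commuting semilinear action of $\Gamma$. The maps $\beta$ glue to a map $M\ra\Delta_r([r-1,\infty))$.

Apart from the formula for the rank in \ref{exact}, we use only two properties of a good radius from here on. They are \ref{regular} (iii) along the graph of $\gamma$, and \ref{junction}. Both pass to subquotients of $M$, because the functors involved are exact and $p$ is always surjective. We therefore regard $r$ as good for all subquotients, and $\Delta_r$ is an exact functor on them.

\subsection{Changing the radius}\label{change}

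We say that a good radius $r'$ {\it follows} $r\in(n-1,n-\frac34)$ if $n<r'<r+1$. By \ref{good}, every large good radius is the start of an infinite chain $r_0,r_1,\dots$ in which each term follows the preceding one. Any two large good radii start chains that meet.

Let $r'$ follow $r$. Every $r'$-tube contains an $r$-tube or the $\tau$-translate of one, after subdividing its interval at $r$ if necessary. So \ref{section} gives maps
$$p:\Delta_{r'}\lra\Delta_r,\qquad s:\Delta_r\lra\Delta_{r'},\qquad ps=1,$$
over $[r'-1,r']$. We extend them to $[r'-1,\infty)$ by pulling back along $\varphi$. This is consistent over the circles $\{r\}$ and $\{r'\}$. Indeed, there the two candidates for $p$ are linear and agree on the image of $M$, and the section is unique.

\section{Decomposition of representations of $\GL_2(L)$}\label{decomposition}

\subsection{The functor $E_r$}

Let $(c,c+1)$ be the levels of the midpoint of $S_r$. Then $n-\frac32<c<n-\frac54$. If $r'$ follows $r$, the corresponding level $c'$ satisfies $r<c'<c+1$. The cell $B=(c,c+1)$ is stable under $\Iw$ and $\omega$. We define
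$$E_r(M)=\Big\{(m,v_+,v_-)\in M(B)\times\Delta_r([c,\infty))^2\ \Big|\ v_+|_{\{c\}}=\res\, m,\ \ v_-|_{\{c\}}=\res(\omega^{-1}m)\Big\}.$$
This is a left exact functor. There is a natural map $M\ra E_r(M)$, given by $m\mapsto(\res_Bm,\beta(m),\beta(\omega^{-1}m))$.

It helps to picture this on the Bruhat--Tits tree. The group $\Iw\cdot L^\times$ is the stabilizer of an oriented edge. The elements $n(u)\tau^j$ and $\omega\, n(u)\tau^j$ with $j\ge1$ represent the edges that point away from it. We call these edges {\it outward}. An element of $E_r(M)$ consists of a section at the midpoint of the base edge, continued along both halves of this edge and along all outward edges.

\begin{prop}\label{onto}
If $r'$ follows $r$, the natural map $E_{r'}(M)\ra E_r(M)$ has a section. The map $M\ra E_r(M)$ is surjective.
\end{prop}

\begin{proof}
Let $B'=(c',l_0',c'+1)$ be the cell attached to $r'$. It is covered by
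$$X_0=(c,\,l_0',\,c+1),\qquad X_+=([c,c'],\,l_0',\,c'+1),\qquad X_-=\omega X_+ .$$
Lemma \ref{section} gives maps $p$ and $s$ between $M(X_+)$ and $\Delta_r([c,c'])$. The map $E_{r'}\ra E_r$ is given by restriction to $B$, by $p$ on $X_\pm$, and by the map $p$ of \ref{change} beyond $c'$.

Let $(m,v_+,v_-)\in E_r(M)$. On $X_0$ take the extension of $m$ by zero, which exists by \ref{sheaf} (ii), (iii). On $X_+$ take $s(v_+)$, and on $X_-$ take $\omega s(v_-)$. The first two agree on $X_0\cap X_+$, since both are the extension by zero of $v_+|_{\{c\}}$. The same holds on $X_0\cap X_-$.

We claim that $s(v_+)$ vanishes on $X_+\cap X_-$, where $y$ has level at least $c+1$. Over $[c,r]$ we can choose the tubes with $l_-<c+1$, since the midpoint of $S_r$ is regular. Over $[r,c']$ all summands $n(u)M(T)$ are modules over $A(I,c',c')$, and $c'<c+1$. In both cases $y$ acts with norm less than the radius of level $c+1$. This proves the claim. By symmetry $\omega s(v_-)$ vanishes there too.

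So the three elements glue to an element $m'\in M(B')$. The triple $(m',s(v_+),s(v_-))$ lies in $E_{r'}(M)$ and lifts the given one.

Now iterate along a chain $r=r_0,r_1,\dots$, with cells $B_j$ and levels $c_j$. We obtain an element of $\varprojlim_jM(B_j)=M$. On $[c,c_j]$, the components $v_\pm$ are recovered from the $B_j$-component by the maps that compute $\beta$. So this element maps to $(m,v_+,v_-)$.
\end{proof}

\begin{cor}\label{stable}
Suppose that $M\ra E_r(M)$ is injective, and let $r'$ follow $r$. Then
$$M(X_0)=M(B),\qquad M(X_+)=\Delta_r([c,c']),\qquad M(X_+\cap X_-)=0,$$
and $p:\Delta_{r'}\ra\Delta_r$ is an isomorphism.
\end{cor}

\begin{proof}
Every $m\in M$ equals the lift of its image that was constructed in \ref{onto}. So $M$ maps into the images of the sections on $X_0$ and $X_+$, and into $s(\Delta_r)$ over $[c',\infty)$. Applying the last statement to $\tau m$, we see that it also holds over $[r'-1,c']$. The images of the sections are submodules, and $M$ generates every $M(U)$.
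\end{proof}

Put
$$\kappa_r(M)=\bigcap_{g\in G}g\cdot\ker\big(M\ra M(P_r)\big).$$
It is the annihilator of the subrepresentation of $\Pi$ generated by the analytic vectors of radius $r$.

\begin{prop}\label{kernel}
The kernel of $M\ra E_r(M)$ is $\kappa_r(M)$. The module $M/\kappa_r(M)$ has finite length.
\end{prop}

\begin{proof}
{\it Step 1: the kernel is contained in $\kappa_r(M)$.} Let $m$ be in the kernel. Take two nearby points $(l_+,l_-)$ and $(l_+',l_-')$ on the graph of $\gamma$, with $l_+<l_+'$. The cell $(l_+',l_-)$ contains $(l_+',l_-')$. It is covered by $(l_+,l_-)$ and the tube over $[l_+,l_+']$. So, starting from $B$, we find that $m$ vanishes on $(r,r+\vep)$.

This cell is stable under $n(\fro)$, and it contains $P_r$ and $\tau(r-1,r+1-\vep)$. Hence every $\tau^{-1}n(-u)m$ vanishes on the cell at the beginning of the graph. It also vanishes on all tubes, so we can repeat the argument. Doing the same for $\omega^{-1}m$, we reach every vertex of the tree. Thus $m\in\kappa_r(M)$.

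{\it Step 2: if $M(P_r)=0$, then $E_r(M)=0$.} The $\tau$-translate of the tube over $\{r-1\}$ lies in $P_r$. So $\cD$ is torsion, and $M(T)$ is finite-dimensional for every tube $T$. The reduction of $M(B)$ vanishes after inverting $x$, and also after inverting $y$. So $M(B)$ is finite-dimensional too. On these modules $e$ and $f$ are nilpotent, and $h$ has eigenvalues in $\frac12\Z$.

A tube with $l_-\ge n$ lies over levels in $(n-2,n-1)$, where $e$ is invertible. So its module is zero. For the other tubes and for $B$, we may lower $l_0$ and $l_-$ to at most $r$ without changing the module. The resulting cell lies in $P_r$, so the module is zero.

The submodule $\kappa_r(M)$ satisfies the hypothesis of Step 2. This proves the first assertion.

{\it Step 3: finite length.} We may assume that $\kappa_r(M)=0$, so that $M=E_r(M)$. By left exactness and \ref{onto}, every subquotient $M'$ of $M$ also satisfies $M'=E_r(M')$. By Step 2, $M'(P_r)\ne0$ if $M'\ne0$. So it suffices to show that the $A(P_r)$-module $M(P_r)$ has finite length.

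It is noetherian. In a descending chain of submodules, the characteristic cycles become constant from some term $\cN$ on. The later terms have finite codimension in $\cN$, so they contain $\bar J\cN$. Hence the chain stops.
\end{proof}

\subsection{Main result: splitting of the tower}

\begin{thm}\label{main}
Let $\Pi$ be a holonomic representation of $\GL_2(L)$. Then $\Pi$ is the locally convex direct sum of countably many closed subrepresentations of finite length.
\end{thm}

\begin{proof}
Choose a chain $r_0,r_1,\dots$ of good radii, and put $M_j=M/\kappa_{r_j}(M)$. These modules have finite length by \ref{kernel}. Since $M_j(P_r)=M(P_r)$ for $r\le r_j$, we have $M=\varprojlim M_j$. So it suffices to show that each map $M_{j+1}\ra M_j$ has a continuous $G$-equivariant section. Then $M$ is a product of modules of finite length, and the theorem follows by duality.

We may thus assume that $r'$ follows $r$ and that $M=E_{r'}(M)$. Put $M''=\kappa_r(M)$ and $\overline M=M/M''=E_r(M)$. The section of \ref{onto} defines a continuous idempotent $\iota$ of $M$ with kernel $M''$. We show that $\iota$ commutes with $G$.

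Let $U$ be the cell $B'$ or an $r'$-tube. We first claim that
$$\Hom_{A(U)}(\overline M(U),M''(U))=0 .$$
Let $\cN$ be the image of such a map. As a submodule of $M''(U)$, it vanishes on $B$ and on the twisted $r$-tubes contained in $U$. By \ref{stable}, the module $\overline M(U)$ is locally on $U$ a direct sum of the modules attached to these cells. So $\cN$ vanishes locally, by \ref{sheaf} (iv). This proves the claim. Consequently there is only one $A(U)$-linear projector $\iota_U$ of $M(U)$ with kernel $M''(U)$, namely the one constructed in \ref{change} and \ref{onto}.

Call a pair $(g,U)$ with $g\in G$ {\it compatible} if
$$\res_U(g^{-1}\iota m)=\iota_U\,\res_U(g^{-1}m)\qquad\mbox{for all }m\in M .$$
By uniqueness, $\iota_U$ commutes with $\Iw$. So compatibility depends only on the oriented edge that $g$ represents. If $U$ is a tube and the edge is outward, then $(g,U)$ is compatible by construction.

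Next let $g\in\Iw\,\tau^i\omega^\epsilon$ with $|i|\le1$ and $\epsilon\in\{0,1\}$. These elements represent the base edge and its neighbours, with both orientations. Let $B^*$ be the cell attached to the third successor of $r$. It is $\Iw$-stable and contains $\tau^i\omega^\epsilon U$. All restriction and extension maps in the first three steps of the proof of \ref{onto} are $A(B^*)$-linear. So $\iota$ induces an $A(B^*)$-linear projector of $M(B^*)$ with kernel $M''(B^*)$. Its conjugates under $\Iw$ are projectors of the same kind. Their base change to $\tau^i\omega^\epsilon U$ must be the transport of $\iota_U$, by uniqueness. So $(g,U)$ is compatible in this case too.

Now let $g_0\in\Iw\cup\{\omega,\tau\}$, and let $(g,U)$ be one of the pairs that occur in the definition of $E_{r'}$. Both $(g,U)$ and $(g_0g,U)$ are among the pairs just treated. So $g_0^{-1}\iota m$ and $\iota g_0^{-1}m$ have the same image in $E_{r'}(M)=M$. The elements $g_0$ generate $G$.
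\end{proof}

\begin{cor}
An indecomposable holonomic representation has finite length. A non-zero holonomic representation has an irreducible subrepresentation and an irreducible quotient. Every vector of a holonomic representation lies in a closed subrepresentation of finite length. \qed
\end{cor}

\section{Representations and $(\varphi,\Gamma)$-modules}\label{functor}

In this section we fix the central character and the scalar $\theta$.

\subsection{The functor $\Delta$}

A {\it generalized $(\varphi,\Gamma)$-module} is the germ, as $l\ra\infty$, of a coherent sheaf $\Delta$ on $\frX_{[l,\infty)}$. It is equipped with an isomorphism $\varphi^*\Delta\simeq\Delta$ and a commuting continuous semilinear action of $\Gamma$. It is {\it $L$-analytic} if the derived action of $\Gamma$ is $L$-linear. The torsion-free ones are the $(\varphi,\Gamma)$-modules over the Robba ring of $\frX$ considered in \cite{BSX}.

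Let $M$ have finite length. Then $\kappa_r(M)=0$ for large $r$. By \ref{stable} and \ref{change}, the germ of $\Delta_r$ is then independent of the good radius $r$. The identifications are canonical, because they commute with $\varphi$ and $\beta$. We denote this germ by $\Delta(M)$, or by $\Delta(\Pi)$.

\begin{thm}\label{exact}
(i) $\Delta$ is an exact functor from holonomic modules of finite length to generalized $L$-analytic $(\varphi,\Gamma)$-modules.

(ii) Let $d$ be the rank of $\Delta(\Pi)$. For large $n$ and good $r\in(n-1,n-\frac34)$, the characteristic cycle at radius $r$ is $dq^{n-1}$ times the sum of the rational lines. In particular, $d=0$ if and only if $\Pi$ is $\frg$-finite.

(iii) $\Delta(\Pi)=0$ if and only if $\Pi$ is finite-dimensional.
\end{thm}

\begin{proof}
(i) Each $\Delta_r$ is exact. A small element ${\rm diag}(u,1)$ acts on $\cD$ by $\exp(h\log u)$ times a value of a locally $L$-analytic character. So the action of $\Gamma$ is $L$-analytic.

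(ii) The first assertion follows from \ref{good}, since $\cD$ has rank $m/q^{n-1}$. The cycle vanishes if and only if $M(P_r)$ is finite-dimensional. This holds for all large $r$ if and only if $JM=0$.

(iii) If $\Delta_r=0$, then $M=E_r(M)=M(B)$. This space is finite-dimensional, as in Step 2 of \ref{kernel}. Conversely, let $M$ be finite-dimensional. Then $\cD$ is torsion, and $E_r(M)$ contains a copy of $\varphi^{j*}\cD$ for every $j\geq 1$. So $\cD=0$.
\end{proof}

\subsection{Uniformly analytic vectors}

The following Liouville-type statement is needed for full faithfulness.

\begin{lemma}\label{liouville}
Let $V\subset\Pi$ be a $G$-stable subspace. Suppose that there is an $r$ such that every element of $V$ extends to a continuous functional on $M(P_r)$. Then $V$ is finite-dimensional.
\end{lemma}

\begin{proof}
Let $m\in M$ and $v\in V$, and put $F(g)=\langle m,gv\rangle$. There is an integer $N$ such that all left and right translates of $F$ by elements of $G$ are rigid analytic on $G_{(N,N,N)}$. Expand
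$$F\big(n(a)\,\bar n(b)\exp(\sigma h)\big)=\sum_jc_j(a,\sigma)\,b^j,\qquad \sigma\in\vpi^N\fro .$$
Translate on the left by $n(a_0)\tau^{i-N}$ and on the right by $\tau^{N-i}$. We find that the series converges for $a$ in the disc $D=a_0+\vpi^i\fro$ and $b\in\vpi^{2N-i}\fro$. In particular, the $c_j$ are entire in $a$. Let $\|c_j\|_D$ be the Gauss norm, and take logarithms to base $|\vpi|^{-1}$. Then
$$\psi(D):=i+\limsup_j\frac1j\log\|c_j\|_D\ \le\ 2N .$$

Let $D^+$ be the next larger disc, and let $D_1,\dots,D_q$ be the next smaller ones. Counting zeros shows that $(q+1)\log\|c\|_D\le\log\|c\|_{D^+}+\sum_\nu\log\|c\|_{D_\nu}$ for every entire function $c$. Therefore
$$(q+1)\psi(D)\le\psi(D^+)+\sum_\nu\psi(D_\nu)-(q-1).$$
Since $\psi$ is bounded above, this forces $\psi=-\infty$. So the series is entire in $(a,b)$. The same holds with $n$ and $\bar n$ interchanged.

Now consider $F(n(a)\bar n(b)n(c))$. If $|bc|$ is less than a small constant, we can rewrite $\bar n(b)n(c)$ in the form $n(\ast)\bar n(\ast)\exp(\sigma h)$ with $\sigma$ small. So the Taylor series at the origin converges on this region, for all $a$. Likewise it converges for small $|ab|$ and all $c$. The logarithmically convex hull of these two regions is the whole space. So the series is entire.

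Thus the germ of $F$ at $1$ extends analytically to the open set $\{g_{21}\ne0\}$ of $\SL_2^{\rm an}$. By symmetry it extends to $\{g_{12}\ne0\}$. The two extensions agree on the intersection, which is connected. The complement of the union has codimension two, and analytic functions extend across such subsets of a normal rigid space \cite{Lu}. So the germ extends to $\SL_2^{\rm an}$.

An analytic function on $\SL_2^{\rm an}$ is uniquely a convergent sum of harmonic homogeneous polynomials in the matrix entries. Indeed, the denominators in the harmonic decomposition grow at most exponentially with the degree. The Casimir operator acts in degree $j$ by $j(j+2)/4$. Our function is an eigenfunction, so it has a single component and is killed by $J$.

Hence $Jv=0$. So $V$ is contained in the dual of the finite-dimensional space $M(P_r)/\bar JM(P_r)$.
\end{proof}

\subsection{Full faithfulness}

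\begin{thm}\label{ff}
Let $\Pi_1$ and $\Pi_2$ be holonomic of finite length, with duals $M_1$ and $M_2$. Assume that $\Pi_1$ has no non-zero finite-dimensional subrepresentation, and that $\Pi_2$ has no non-zero $\frg$-finite quotient. Then $\Delta(M_2)$ is torsion-free, and
$$\Hom_G(M_1,M_2)\lra\Hom_{\varphi,\Gamma}(\Delta(M_1),\Delta(M_2))$$
is bijective.
\end{thm}

\begin{proof}
By assumption, $M_2$ has no non-zero finite-dimensional $\frg$-submodule. So injectivity follows from \ref{exact} (iii). Write $\Delta_i=\Delta(M_i)$, and let $\alpha:\Delta_1\ra\Delta_2$ be a morphism. Choose a chain of radii $r_0,r_1,\dots$ that are good for both modules. Take $r=r_0$ so large that $M_i=E_r(M_i)$ and that $\alpha$ is defined on $\frX_{[r-1,\infty)}$.

{\it Step 1.} In $E_r(M_2)$, the triples $(m,0,0)$ form a finite-dimensional $\frg$-module. So do the triples $(0,v,0)$ in which $v$ is a torsion section supported at a given level. Both modules vanish. Hence $\Delta_2$ is torsion-free.

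Let $V_i=\varinjlim_j\Delta_i([c_j,\infty))^2$. This is the analogue of Colmez's $\Delta\boxtimes{\mathbb P}^1$. The map $\beta_i:M_i\ra V_i$ is given by $\beta$ and $\beta\omega^{-1}$. By unique continuation, $\beta_2$ is injective.

{\it Step 2.} An element of $V_i$ is a family of sections of $\cD$, indexed by the distant outward edges and compatible at the vertices. An element $g\in G$ permutes the distant outward edges. If $g_1$ is one of our representatives, then $gg_1=g_2k$ with another representative $g_2$ and with $k\in\Iw\cdot L^\times$. Letting $k$ act on $\cD$ defines an action of $G$ on $V_i$, for which $\beta_i$ is equivariant. The compatibility conditions are preserved, because the isomorphism \ref{junction} is $\Iw$-equivariant. As the edge tends to infinity, the $\bar n$-component of $k$ tends to $1$.

The map $\alpha$ commutes with $n(\fro)$, with $\Gamma$ and with the centre. So it commutes with $e$ and $h$. It also commutes with $f$, because $ef$ is a polynomial in $h$ and $e$ is injective on $\Delta_2$. Hence it commutes with $\bar n(u)=\exp(uf)$ on $\cD$ for small $u$. It follows that $\alpha:V_1\ra V_2$ is $G$-equivariant.

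{\it Step 3.} By \ref{stable} and \ref{sheaf} (i), the sequence
$$0\ra M_2(B_k)\ra M_2(B_j)\oplus\Delta_2([c_j,c_k])^2\ra\Delta_2(\{c_j\})^2\ra0$$
is exact for $k=j+1$. By induction it is exact for all $k>j$. Put
$$Q_j=\Delta_2(\{c_j\})^2/M_2(B_j)\simeq\Delta_2([c_j,c_k])^2/M_2(B_k).$$
The map $M_2(B_j)\ra\Delta_2(\{c_j\})^2$ has closed image. Indeed, its reduction is the localization at $x$ and at $y$, which has finite-dimensional kernel. So $Q_j$ is a Banach space.

Taking $k=j+2$ and restricting to the circle $\{c_{j+1}\}$ gives a compact map $Q_j\ra Q_{j+1}$. It is injective by unique continuation. A locally convex inductive limit of Banach spaces under injective compact maps is Hausdorff \cite[16.10]{NFA}. So continuous functionals separate the points of $Q=\varinjlim Q_j$. Since $M_2=E_{r_j}(M_2)$, the kernel of $V_2\ra Q$ is $\beta_2(M_2)$.

{\it Step 4.} Let $\Lambda$ be the space of functionals on $V_2$ that vanish on $\beta_2(M_2)$ and are continuous on every $\Delta_2([c_j,\infty))^2$. It is $G$-stable, and it contains the dual of $Q$. The restriction of $\ell\in\Lambda$ to $\Delta_2([c_0,\infty))^2$ extends continuously to some $\Delta_2([c_0,c_k])^2$. There it kills $M_2(B_k)$, by density. So it factors through $Q_0$.

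Hence the functionals $\ell\circ\alpha\circ\beta_1$ form a $G$-stable subspace of $\Pi_1$, all of whose elements extend to $M_1(B_0)$. By \ref{liouville} this subspace is finite-dimensional. By assumption it is zero.

Step 3 now shows that $\alpha\beta_1(M_1)\subset\beta_2(M_2)$. The resulting map $M_1\ra M_2$ is $G$-equivariant, and it is continuous by the closed graph theorem. It induces $\alpha$, since both maps commute with $\varphi$ and agree on $\beta(M_1)$.
\end{proof}

\end{document}
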